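\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Ap}{\mathbb{A}^{p}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\spin}{\mathrm{spin}}
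\newcommand{\As}{\mathrm{As}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[A torsion theta lift and Galois representations]{A torsion theta lift and Galois representations for closed hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Galois representations to the mod $p$ cohomology of the closed hyperbolic three-manifolds defined by a quaternion algebra over an imaginary quadratic field that does not descend to $\QQ$. For every non-Eisenstein eigensystem modulo a good prime $p$ we construct the predicted four-dimensional Asai representation. We also construct a two-dimensional representation with the predicted Frobenius polynomials at the split primes outside at most $17$ residue classes mod $p$. The proof lifts torsion classes to the higher coherent cohomology of a Shimura variety by an algebraic theta kernel. We show that the lift is non-zero by finding a closed geodesic of real trace on which the class is non-zero, and isolating that geodesic in a Fourier--Jacobi coefficient.
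\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $F$ be an imaginary quadratic field with conjugation $c$, and let $D$ be a quaternion algebra over $F$. For a compact open subgroup $K \subset \PGL_1(D)(\mathbb{A}_{F,f})$ we consider the hyperbolic three-orbifold
\[ Y_K = \PGL_1(D)(F) \bs \big(\HH \times \PGL_1(D)(\mathbb{A}_{F,f})/K\big). \]
Let $S$ be a finite set of rational primes, containing $2$ and $3$, outside of which $F$ and $D$ are unramified and $K$ is hyperspecial. For $p$ a prime, the Hecke operators $T_v$, $v \nmid Sp$, act on $H^1(Y_K,\overline{\FF}_p)$. Our subject is the Galois representations that should be attached to their eigenvalues.

For an eigensystem that lifts to characteristic zero, these are provided by the Jacquet--Langlands correspondence \cite{JL} together with \cite{HST,Ta,BH}. Most eigensystems are expected not to lift, and to come instead from torsion in $H_1(Y_K,\ZZ)$ (see \cite{BV}). When $D=M_2(F)$, Scholze \cite{Sch} treats the torsion by finding $Y_K$ in the boundary of a unitary Shimura variety. In this paper we treat the algebras $D$ for which the analogous unitary group does not exist.

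\subsection{Reciprocity for torsion classes}
Fix a non-zero $\varphi \in H^1(Y_K,\overline{\FF}_p)$ with $T_v\varphi=a_v\varphi$ for all $v\nmid Sp$, and put
\[ P_v(X)=X^2-a_vX+Nv. \]
The following is the analogue for $D^\times$ of a conjecture of Ash \cite{Ash}. It is part of the reciprocity conjecture studied by Calegari and Venkatesh \cite{CV}.

\begin{conjecture}\label{conj}
There is a semisimple $\rho: \Gal(\overline{F}/F) \to \GL_2(\overline{\FF}_p)$, unramified outside $Sp$, such that $\rho(\Frob_v)$ has characteristic polynomial $P_v$ for $v \nmid Sp$.
\end{conjecture}

It would follow from \cite{Sch} and a Hecke-equivariant Jacquet--Langlands correspondence for torsion. Such a correspondence is itself a conjecture; what is compared in \cite{CV} is the orders of the torsion groups. To apply Scholze's method directly, one needs $D^\times$ to be a Levi subgroup of a unitary group. This requires an involution of the second kind on $D$, which exists only when $D$ descends to $\QQ$.

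\begin{example}
If $D$ is ramified at a split place $v$ but not at $v^c$, then $D$ does not descend. In that case $Y_K$ is compact and contains no immersed totally geodesic surface. We know of no earlier construction in the literature of Galois representations for the odd torsion in the homology of such a manifold.
\end{example}

\subsection{Galois representations when $D$ does not descend}
\subsubsection{Hypotheses}\label{sss.hyp}
Throughout the paper we assume:
\begin{enumerate}
\item $D$ is not of the form $D_0\otimes_\QQ F$ for a quaternion algebra $D_0/\QQ$;
\item $p \notin S$;
\item $\varphi$ is \emph{non-Eisenstein}, meaning that $a_v^2 \neq (1+Nv)^2$ for infinitely many $v$.
\end{enumerate}
We make no assumption on the multiplicity of the eigensystem.

\subsubsection{The Asai representation}
For a prime $\ell \notin S\cup\{p\}$, put
\[ \As_\ell(X)=\begin{cases} \prod_{P_v(\alpha)=P_{v^c}(\beta)=0}(X-\alpha\beta) & \text{if } \ell=vv^c \text{ splits in } F,\\ P_\ell(X)(X^2-\ell^2) & \text{if } \ell \text{ is inert in } F,\end{cases} \]
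with roots counted with multiplicity. These are the Frobenius polynomials that Conjecture \ref{conj} predicts for the tensor induction of $\rho$.

\begin{maintheorem}\label{thm.A}
There is a unique semisimple continuous representation
\[ r:\Gal(\overline{\QQ}/\QQ)\to \GL_4(\overline{\FF}_p), \]
unramified outside $S\cup\{p\}$, such that $r(\Frob_\ell)$ has characteristic polynomial $\As_\ell$ for every $\ell\notin S\cup\{p\}$.
\end{maintheorem}

\subsubsection{The two-dimensional representation}
Call a place $v\nmid Sp$ \emph{good} if it is split over $\QQ$ and $Nv^j\not\equiv -1 \bmod p$ for $1\le j\le 6$. The last condition excludes at most $17$ residue classes mod $p$, whatever the size of $p$.

\begin{maintheorem}\label{thm.B}
There is a semisimple continuous representation
\[ \rho:\Gal(\overline{F}/F)\to \GL_2(\overline{\FF}_p), \]
unramified outside $Sp$ and with cyclotomic determinant, such that $\rho(\Frob_v)$ has characteristic polynomial $P_v$ for every good $v$.
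\end{maintheorem}

\begin{remark}
Both proofs use the theorem of Kret and Shin \cite{KS}, and so share its dependence on Arthur's endoscopic classification.
\end{remark}

\subsubsection{Related work}
In characteristic zero, the plan of applying a theta lift from $\mathrm{GO}(3,1)$ and then separating $\rho$ from its conjugate by quadratic twists is due to Harris, Soudry and Taylor \cite{HST,Ta}. They lift to genus two. We do not know how to prove that this lift is non-zero mod $p$, and we lift to genus eight.

Our kernel is an integral version of that of Kudla and Millson \cite{KM}. The idea of obtaining indefinite theta functions from the cohomology of non-ample line bundles is not ours: an algebraic theory of this kind has been announced by Kallal \cite{Ka}, and a related construction appears in \cite{GKMP}. We prove what we need from it. For manifolds of simplest type, Christensen \cite{Ch} relates linking numbers of the Kudla--Millson geodesics to non-holomorphic Siegel modular forms. The $L$-values that govern \S\ref{sec.curve} also occur in the work of Darmon, Harris, Rotger and Venkatesh \cite{DHRV} on dihedral forms of weight one. Other borrowed arguments are credited where they are used.

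\subsection{The remaining primes}
Theorem \ref{thm.B} falls short of Conjecture \ref{conj}. At a split place that is not good we have only the information in Theorem \ref{thm.A}, which determines the unordered pair $\{a_v,a_{v^c}\}$ up to a common sign. The reason is the factor $\prod_j(1+\ell^j)$ in Proposition \ref{prop.hecke}, which vanishes at these places. At an inert place, $a_v$ is determined by $r$, but we do not compare it with $\rho$. We say nothing about the primes in $S\cup\{p\}$.

\subsection{Outline}
Notation is fixed in \S\ref{sec.prelim}, which also contains a lemma on $L$-values of ring class characters. In \S\ref{sec.geodesics} we show that $\varphi$ is non-zero on a closed geodesic whose trace is a rational integer. In \S\ref{sec.theta} we define the theta lift and compute its Hecke eigenvalues.

Geodesics of real trace appear in the Fourier--Jacobi coefficients of the lift, but only in sums over the class group of a real quadratic field, and such a sum can vanish mod $p$. In \S\ref{sec.curve} we show that theta classes on the sixth power of a Shimura curve separate the elements of this class group. In \S\ref{sec.nonvanishing} we use this to exhibit a coefficient with a single term. Finally, in \S\ref{sec.galois} we move the eigensystem to a definite group, using Hasse invariants and evaluation at supersingular points, and deduce Theorems \ref{thm.A} and \ref{thm.B}.

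\section{Preliminaries}\label{sec.prelim}

\subsection{Conventions}
We write $k=\overline{\FF}_p$ and $\Lambda=\overline{\ZZ}_p$, and fix an isomorphism $\overline{\QQ}_p\cong\CC$. The valuation $v_p$ is normalized by $v_p(p)=1$, and $\Ap$ is the ring of finite ad\`eles of $\QQ$ away from $p$. Frobenius elements are arithmetic, $\cyc$ is the mod $p$ cyclotomic character, and $\eta$ is the quadratic character of $F/\QQ$. Note that $p\geq5$. After conjugating $K$ we assume that $\varphi$ is non-zero on the identity component of $Y_K$.

We also fix an arbitrary prime $\ell_0\notin S\cup\{p\}$. Every auxiliary choice will be made unramified at $\ell_0$, and we will let $\ell_0$ vary in \S\ref{ss.proofs}.

\subsection{Skew-Hermitian modules}\label{ss.V}
The corestriction of $D$ to $\QQ$ is $M_2(B)$ for an indefinite quaternion algebra $B$. By \ref{sss.hyp}(1), $B$ is a division algebra. Its discriminant $\Delta$ is supported on $S$. Fix a maximal order $\Oc_B$ and put $\Oc=\Oc_B\otimes\Zp$.

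The canonical involution of $D$ induces an orthogonal involution of $M_2(B)$, adjoint to a skew-Hermitian form $h$ on $B^2$. Let $G$ and $\wt{G}$ be the identity components of its isometry and similitude groups, and write $\nu$ for similitude factors. By \cite[\S15.B]{KMRT},
\[ \wt{G}/\mathbb{G}_m=\Res_{F/\QQ}\PGL_1(D), \]
and $g\mapsto g\otimes g^c$ identifies $\Res_{F/\QQ}\SL_1(D)$ with the simply connected cover of $G$. Where $B$ splits, $h$ is Morita equivalent to a quaternary quadratic form with discriminant character $\eta$. We scale $h$ so that, for each $q\notin S$, the group $K_q$ is the image of the stabilizer of a self-dual lattice. The lattice at $p$ defines a unimodular skew-Hermitian $\Oc$-module $V$.

For a pure quaternion $\delta\in\Oc^\times$, let $\langle\delta\rangle$ be the corresponding module of rank one. The pure quaternions of negative square form two cones; we call one of them \emph{positive}, and normalize the real Morita equivalence so that positive $\delta$ give positive definite planes. We choose the sign of $h$ so that $V$ has signature $(3,1)$. Thus $V_\RR=\RR^{3,1}\otimes\RR^2$, and a point $y\in\HH$ determines a subspace $V_y^+=\RR^3\otimes\RR^2$ of codimension two.

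Suppose that $x\in V$ and that $\delta=h(x,x)$ is a positive unit. Then $V=\langle\delta\rangle\oplus V'$, where $V'$ has signature $(1,1)$. The stabilizer $T\subset G$ of $x$ is the norm one torus of a real quadratic field, and
\[ c_x=\{y\in\HH: x\in V_y^+\} \]
is a geodesic. By Witt's theorem, $G(\Zp)$ acts transitively on the vectors of norm $\delta$ (every rational isometry is proper, because $B$ is a division algebra). The same holds for $G(\ZZ_q)$ acting on the self-dual lattice, if $q\notin S$ and $\delta$ is a unit at $q$.

\subsection{Abelian schemes with quaternionic multiplication}
A \emph{QM scheme of rank $n$} is an abelian scheme $A$ of relative dimension $2n$, up to prime-to-$p$ isogeny, with an action of $\Oc$ and an antisymmetric prime-to-$p$ quasi-isogeny $\lambda^-:A\to A^\vee$. We require that $b^\vee\lambda^-=\lambda^-\bar b$ for $b\in\Oc$, and that $\lambda^-\delta$ be a polarization for positive $\delta$.

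For a unimodular skew-Hermitian module $V_1$ with form $h_1$, the abelian scheme $V_1\otimes_\Oc A$ carries the symmetric quasi-isogeny $h_1\otimes\lambda^-$. If $V_1$ has signature $(a,b)$, this is non-degenerate of index $nb$.

\subsection{Twists of ring class characters}
The following lemma will be used in \S\ref{ss.separation}. The manipulation of Selmer groups in its proof is that of Mazur and Rubin \cite{MR}. For the use of twists of $p$-power order at auxiliary primes in non-vanishing problems, compare \cite{KN}.

\begin{lemma}\label{lem.Lvalue}
Let $E$ be a real quadratic field and $\chi$ a totally odd ring class character of $E$ of order prime to $p$, with $\chi^2\ne1$. Assume that $E$ and $\chi$ are unramified at $p$. Then there are $N\geq0$, a finite set of primes $Q$ avoiding any given finite set, and a ring class character $\xi$ of order $p^N$, such that:
\begin{enumerate}
\item each $q\in Q$ is inert in $E$, $p^N$ exactly divides $q+1$, and the units of $E$ are $p^N$-th powers mod $q$;
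\item $\xi$ is unramified outside $Q$ and totally ramified at each $q\in Q$;
\item $v_p(L(0,\chi\xi))<1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We also regard $\chi$ as $k$-valued. If $q\equiv-1\bmod p$ is inert and prime to the conductor, then $H^1(E_q,\chi)=\Hom(E_q^\times,k)$ is the sum of the unramified line and the \emph{transverse} line of homomorphisms trivial on $\QQ_q^\times$. For a set $Q$ of such primes, let $\Sel(Q)\subset H^1(E,\chi)$ consist of the classes transverse at $Q$ and unramified elsewhere. Since $\chi$ is totally odd, the Greenberg--Wiles formula shows that the dual Selmer group $\Sel(Q)^*\subset H^1(E,\chi^{-1}\cyc)$ has the same dimension. Put $d=\dim\Sel(\emptyset)$. If $d=0$ we take $N=0$ and $Q=\emptyset$. Otherwise we take $N$ with $2d<p^{N-1}(p-1)$.

\emph{Choice of $Q$.} Let $E_\chi$ be the field cut out by $\chi$. Let $L$ be obtained from $E_\chi(\mu_{p^N})$ by adjoining the $p^N$-th roots of all $\alpha\in E^\times$ whose divisor is divisible by $p^N$. Then $L/\QQ$ is Galois and $\Gal(E_\chi/E)$ is a direct factor of $\Gal(L/E)$. Also $\mu_{p^{N+1}}\not\subset L$, since the action on the Kummer part is cyclotomic. Choose $\tau\in\Gal(\overline\QQ/\QQ)$ non-trivial on $E$ and equal to $-1$ on $\mu_{p^N}$. After raising it to a power of $p$, we may assume that $\tau^2$ fixes $L$.

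Suppose that $\Sel(Q)\neq0$, and take non-zero $s\in\Sel(Q)$ and $s^*\in\Sel(Q)^*$. They remain non-zero over $L$, because the central subgroup $\Gal(E_\chi/E)$ acts non-trivially on the coefficients. For $g\in\Gal(\overline L/L)$,
\[ s((\tau g)^2)=s(\tau^2)+s(\tau^{-1}g\tau)+s(g). \]
The last two terms transform by the distinct characters $\chi^{-1}$ and $\chi$, so this is a non-constant affine function of $g$. The same is true for $s^*$, and for the action of $(\tau g)^2$ on $\mu_{p^{N+1}}$. As $p>3$, some $g$ makes all three non-trivial. The Chebotarev theorem then gives a prime $q$ as in (1) at which $s$ and $s^*$ are both non-zero.

By reciprocity against $s^*$, any class in $\Sel(Q\cup\{q\})$ is unramified at $q$, hence zero at $q$. So $\Sel(Q\cup\{q\})$ is a proper subspace of $\Sel(Q)$. We therefore reach $\Sel(Q)=0$ with $|Q|\le d$.

\emph{Choice of $\xi$.} All the elements $\alpha$ above are $p^N$-th powers modulo each $q\in Q$. By class field theory there is a $\ZZ/p^N$-valued character of $E$ ramified only at $q$, and totally ramified there. Its anti-invariant part under $\Gal(E/\QQ)$ has the same properties and is a ring class character. Let $a$ be the sum of these over $Q$, let $\xi$ be the corresponding character of order $p^N$, and let $E'$ be the CM field cut out by $\chi\xi$. At each $q\in Q$, the reduction of $a$ spans the transverse line.

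Write $k[\ZZ/p^N]=k[y]/y^{p^N}$. By Shapiro's lemma the $\chi$-part $\mc{C}$ of $\Hom(\Cl(E'),k)$ embeds in $H^1(E,\chi\otimes k[y]/y^{p^N})$. Since $H^0(E,\chi)=0$, the $y$-torsion $\mc{C}[y]$ embeds in the space of classes in $H^1(E,\chi)$ unramified outside $Q$. That space has dimension at most $|Q|$, as $\Sel(Q)=0$. If $s\in\mc{C}[y]$ is divisible by $y$ in $\mc{C}$, then $s\cup a=0$. The cup product on $H^1(E_q,k)$ is perfect and alternating, so $s$ is transverse at $Q$, and $s=0$. Thus $\mc{C}=\mc{C}[y]$ has dimension at most $d$. Conjugating by $\tau$, the same holds for the $\chi^{-1}$-part.

\emph{The $L$-value.} Dasgupta and Kakde \cite[Theorem 1.4]{DK} prove that, away from $2$, the Fitting ideal of the dual of the minus part of the $\mathfrak{t}$-smoothed class group of an abelian CM extension is the Sinnott--Kurihara ideal. Take for $\mathfrak{t}$ a large prime split in $E_\chi$ with $N\mathfrak{t}\not\equiv1\bmod p$, so that smoothing has no effect at $p$. The faithful character $\chi\xi$ sends the Sinnott--Kurihara ideal to the ideal generated by $L(0,(\chi\xi)^{-1})=L(0,\chi\xi)$. This is therefore the Fitting ideal of $\Cl(E')^\vee\otimes_{\chi\xi}W(k)[\mu_{p^N}]$. The reduction mod $p$ of this module has dimension at most $d$, which is less than half the ramification index of $W(k)[\mu_{p^N}]$. So the module has length at most $d$, and (3) follows.
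\end{proof}

\section{Geodesics of real trace}\label{sec.geodesics}
This section produces the geodesic on which we will test $\varphi$. The statement is in \S\ref{ss.geod-statement}. In \S\ref{ss.counting} we show that geodesics of real trace are numerous and well separated, and in \S\ref{ss.covers} we deduce that certain covers in which they all close up are small. This is an arithmetic analogue of Gromov's observation that random groups of density greater than $1/2$ collapse. The proof is completed in \S\ref{ss.geod-proof}.

\subsection{Statement}\label{ss.geod-statement}
Let $\Gamma\subset\SL_1(D)(F)$ be the preimage of $K$, and $\Oc_D$ a maximal order containing it. Since $p$ is odd, $\varphi$ defines a non-zero homomorphism $\Gamma\to k$. Let $\Gamma'\subset\Gamma$ be the principal congruence subgroup of $\Oc_D^1$ of a sufficiently divisible level $N_0$ supported on $S$.

\begin{theorem}\label{thm.geodesic}
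There is $\gamma\in\Gamma'$ with $\varphi(\gamma)\neq0$ whose trace is a rational integer $\tau>2$ with $\tau^2-4$ prime to $p\ell_0$.
\end{theorem}

For the rest of the section we suppose that $\varphi$ vanishes on all such elements. Fix a prime $\ell\notin S\cup\{p,\ell_0\}$. We will show that $a_v^2=(1+Nv)^2$ for $v\mid\ell$, contradicting \ref{sss.hyp}(3). Put $\mathsf{G}=\SL_2(\CC)$ and $a_r=\mathrm{diag}(\exp(r/2),\exp(-r/2))$. The integer $e$ will tend to infinity, and implied constants do not depend on it.

\subsection{Counting geodesics}\label{ss.counting}
Choose representatives $\Oc'$ for the conjugacy classes of maximal orders, all equal to $\Oc_D$ above $p\ell\ell_0$. Choose $m_0$ prime to $p\ell\ell_0$, divisible by $4$ and by the primes in $S$, such that $m_0\Oc'\subset N_0\Oc_D$ for each $\Oc'$. Put $m=m_0\ell^{4e}$, and let $R=24\log m+O(1)$ be a real number.

For $s\in\ZZ_{>0}$ put $t=1+m^2s$ and $d=s(2+m^2s)$, so that $t^2-m^2d=1$. Fix a class for $s$ modulo a power of $m_0$ which determines the valuations of $d$ at the primes dividing $m_0$, and makes $d$ a non-square at each place where $D$ ramifies. This is possible because $d$ is $2s$ times a square at those primes. Let $\mc{I}$ be the set of $s$ in this class for which
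\[ |2\operatorname{arccosh}t-R|\le m^{-2} \]
and $d$ is prime to $p\ell\ell_0$ and squarefree away from $m_0$. Here $s\asymp m^{10}$ ranges over an interval of length $\asymp m^8$, and only primes $\ll m^6$ have to be sieved. Hence $|\mc{I}|\asymp m^8$, and $d\asymp m^{22}$.

Let $\mc{X}$ be the set of $x\in D$ with $m_0x\in N_0\Oc_D$ and $x^2=d$ for some $s\in\mc{I}$. Then $\gamma_x=t+mx$ is an element of the kind described in Theorem \ref{thm.geodesic}, and $\gamma_x\equiv1\bmod\ell^{4e}$. The set
\[ A_x=\{g\in\mathsf{G}: g^{-1}xg=\mathrm{diag}(\sqrt d,-\sqrt d)\} \]
is a coset of the diagonal torus, and
\begin{equation}\label{eq.period}
\gamma_xg=ga_{R_x}\ \text{ for } g\in A_x,\qquad |R_x-R|\le m^{-2}.
\end{equation}
Haar measure on the torus gives a measure on $\Gamma\bs\bigsqcup_{x\in\mc{X}}A_x$, of total mass $\mc{M}$ say. Let $\sigma$ be its image in $\Gamma\bs\mathsf{G}$, divided by $\mc{M}$. The next estimate is a version of Linnik's basic lemma (cf.\ \cite{ELMV}).

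\begin{lemma}\label{lem.linnik}
Let $\Omega\subset\mathsf{G}$ be compact and $|r|=12\log m+O(1)$. The pairs $(\Gamma g,\Gamma gb)$ with $b\in\Omega\cap a_r\Omega a_{-r}$ have $\sigma\times\sigma$-measure $O_\epsilon(m^{-24+\epsilon})$.
\end{lemma}
\begin{proof}
The field $F(\sqrt d)$ embeds in $D$ and has discriminant $\asymp d^2$. Its id\`ele group acts on the maximal orders of $D$ containing its ring of integers. It follows that the number of $\Gamma$-orbits of $x$ with $x^2=d$ is at least a constant times its class number. Each orbit contributes at least a constant times its regulator to $\mc{M}$. By the Brauer--Siegel theorem, $\mc{M}\gg m^{30-\epsilon}$.

Suppose that $g\in A_{x_1}$ and $gb\in A_{x_2}$, with $b=(b_{ij})$ as in the statement. Then $|b_{12}b_{21}|\ll m^{-12}$, and
\[ n:=\tr(x_1x_2)=2\sqrt{d_1d_2}\,(1+2b_{12}b_{21}). \]
As $n$ lies in a fixed lattice of $\CC$, there are $O(m^{20})$ possibilities for it given $d_1,d_2$, and $O(m^{36})$ possibilities for $(d_1,d_2,n)$.

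If $n^2=4d_1d_2$, then $x_1$ and $x_2$ are proportional, because $D$ is a division algebra. Our conditions on $d$ then force $x_2=\pm x_1$. Such pairs contribute $O(1/\mc{M})$.

Otherwise all pairs with the given $(d_1,d_2,n)$ are conjugate under $D^\times$. Up to a constant, the number of $\Gamma$-orbits of them is at most the number of maximal orders containing one pair. At a place $w\nmid m_0$ we have $w(d_i)\le1$, so the maximal orders containing $x_i$ form a vertex, an edge or a line of the tree. The intersection of these two sets has at most $1+w(n^2-4d_1d_2)$ vertices, as one sees from the discriminant of the order generated by $x_1,x_2$. At $w\mid m_0$ the same holds up to a constant. By the divisor bound there are $O(m^\epsilon)$ orbits.

For each orbit, $|b_{12}b_{21}|$ is fixed and is at least $m^{-O(1)}$. Moving $g$ and $gb$ by $a_u$ multiplies $b_{12}$ and $b_{21}$ by $\exp(\mp u)$, so the orbit contributes a mass $O(\log m)$. The total is $O(m^{36+\epsilon}/\mc{M}^2+1/\mc{M})$.
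\end{proof}

\subsection{A family of covers}\label{ss.covers}
Let $\Gamma[1/\ell]$ be the group obtained by dropping the integrality condition at $\ell$. Say that $g\in\Gamma[1/\ell]$ has \emph{height $\le e$} if $\ell^eg\in\Oc_D$. In that case $\varphi^g(\gamma)=\varphi(g^{-1}\gamma g)$ is defined on $\Gamma(\ell^{2e})$. Let $\Gamma_e\subset\Gamma(\ell^{2e})$ be the common kernel of these $\varphi^g$. It is normal of finite index in $\Gamma$, and our supposition gives
\begin{equation}\label{eq.killed}
g\gamma_xg^{-1}\in\Gamma_e\quad\text{for } x\in\mc{X}\text{ and } g \text{ of height}\le e.
\end{equation}

\begin{lemma}\label{lem.index}
We have $\log[\Gamma:\Gamma_e]=O(e)$.
\end{lemma}
\begin{proof}
Fix a smooth, compactly supported, bi-$\mathrm{SU}(2)$-invariant probability density $\beta$ on $\mathsf{G}$. We take it to be of positive type and positive on a large ball. For a probability measure $\sigma'$ on $\Gamma\bs\mathsf{G}$, let $\mu_r(\sigma')$ be the law of
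\[ (gb,\;ga_rb')\in\Gamma\bs(\mathsf{G}\times\mathsf{G}), \]
where $g$ has law $\sigma'$ and $b,b'$ are independent with law $\beta$. Write $\mu_r$ when $\sigma'$ is Haar measure. For $|r|=12\log m+O(1)$ these measures are all supported on a common set of volume $O(m^{24})$. By Lemma \ref{lem.linnik}, $\|\mu_r(\sigma)\|_2^2\ll m^{-24+\epsilon}$.

Let $\mathsf{T}$ be the averaging Hecke operator attached to $\mathrm{diag}(\ell^e,\ell^{-e})$. By \cite{JL,GJ} its norm on the orthogonal complement of the constants in $L^2(\Gamma\bs\mathsf{G})$ is $O(m^{-\delta})$ for some $0<\delta<1$. Let it act on $\Gamma\bs(\mathsf{G}\times\mathsf{G})$ through the first of the coordinates $(\Gamma g_1,g_1^{-1}g_2)$. Then $\mathsf{T}\mu_r(\sigma)=\mu_r(\mathsf{T}\sigma)$, and $\mu_r$ is the average of $\mu_r(\sigma)$ over that coordinate. By Cauchy--Schwarz,
\[ \|\mu_r(\mathsf{T}\sigma)-\mu_r\|_1\ll m^{-\delta/2}. \]

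Denote by a bar the image of a measure after dividing also by $\Gamma_e$ acting on the second copy of $\mathsf{G}$. Given $r,r'=12\log m+O(1)$, take $R=r+r'$. By \eqref{eq.period}, \eqref{eq.killed} and the smoothness of $\beta$, the measures $\bar\mu_r(\mathsf{T}\sigma)$ and $\bar\mu_{-r'}(\mathsf{T}\sigma)$ differ by $O(m^{-2})$ in $L^1$. Since $\mu_{-r'}=\mu_{r'}$, we get
\[ \|\bar\mu_r-\bar\mu_{r'}\|_1\ll m^{-\delta/2}. \]
Convolving $\mu_r$ with $\beta$ in the second variable gives an average of the $\mu_{r'}$ with $r'=r+O(1)$. Hence, conditioning on a suitable value of the first variable, we find a probability density $f$ on $\Gamma_e\bs\mathsf{G}$ such that
\[ \|f\|_\infty\ll1,\qquad \|f*\beta-f\|_1\ll m^{-\delta/2}, \]
and $f$ is supported on a ball $\mc{B}$ of radius $O(e)$ about the identity.

We finish with the isoperimetric argument of \cite{CS}. Fix generators of $\Gamma$ and a bounded fundamental domain $\mc{D}$. For $\psi\in L^2(\mc{B})$ define $\psi'$ on $\Gamma/\Gamma_e$ by $\psi'(\gamma)=\|\psi\|_{L^2(\gamma\mc{D})}$. It is supported on a word ball of radius $e'=O(e)$. The square of the norm of its difference with its translate by a generator is $O(\|\psi\|^2-\langle\psi*\beta,\psi\rangle)$.

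Suppose that $\Gamma/\Gamma_e$ has an element of word length $2e'+1$. Translation by it moves the support of $\psi'$ off itself, so
\[ \|\psi\|^2\ll e^2(\|\psi\|^2-\langle\psi*\beta,\psi\rangle). \]
The positive operator $P\psi=1_{\mc{B}}\cdot(\psi*\beta)$ on $L^2(\mc{B})$ therefore has norm at most $1-c_1/e^2$, with $c_1>0$. As $\log\mathrm{vol}(\mc{B})=O(e)$, we have $\|P^jf\|_1<1/2$ for some $j=O(e^3)$. But $\|P^jf-f\|_1\ll jm^{-\delta/2}$, a contradiction for large $e$. So $\Gamma/\Gamma_e$ has diameter $O(e)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.geodesic}}\label{ss.geod-proof}
By strong approximation, $\varinjlim_j\Hom(\Gamma(\ell^j),k)$ is a smooth representation of $\SL_2(F\otimes\QQ_\ell)$. It contains $\Hom(\Gamma,k)$, because $\SL_2(\Oc_F/\ell^j)$ is perfect. By Lemma \ref{lem.index}, the translates of $\varphi$ by elements of height $\le e$ span a space of dimension $O(e)$.

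Suppose that $\varphi$ is not fixed by the upper unipotent subgroup. Then this span contains an eigenvector for the unipotent matrices with entries in $\ell^{-e}\Oc_F$ whose character has order $\gg\ell^e$. Its translates by $\mathrm{diag}(u,u^{-1})$, $u\in\ZZ_\ell^\times$, lie in the same span and have $\gg\ell^e$ distinct characters, which is impossible. The same applies to the lower unipotent subgroup, so $\varphi$ is fixed by $\SL_2(F\otimes\QQ_\ell)$.

For $v\mid\ell$, the operator $T_v^2-(1+Nv)$ is a double coset operator of this group. It therefore acts on $\varphi$ by its degree $Nv(1+Nv)$, and $a_v^2=(1+Nv)^2$. \qed

\section{The theta lift}\label{sec.theta}
We define theta classes in \S\ref{ss.theta-classes} and relate them to the Weil representation in \S\ref{ss.weil}. In \S\ref{ss.lift} we define the lift of $\varphi$ and determine its Hecke eigenvalues.

\subsection{Theta classes}\label{ss.theta-classes}
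Let $\pi:X\to Z$ be an abelian scheme up to prime-to-$p$ isogeny over a $\Lambda$-scheme, with a symmetric prime-to-$p$ quasi-isogeny $\lambda:X\to X^\vee$ of index $i$. On a cofinal system of models $X'$ of $X$, the map $\lambda/2$ is a homomorphism. We let $\mc{L}$ be the pullback of the Poincar\'e bundle by $(1,\lambda/2)$. These symmetric rigidified line bundles are compatible under pullback.

By the index theorem \cite[\S16]{Mu1}, $R\pi_*\mc{L}$ is a vector bundle in degree $i$. Its rank is prime to $p$ and its formation commutes with base change. Put
\[ \mc{W}(X)=\varinjlim_{X'}R^i\pi_*\mc{L}. \]
The transition maps are split injective. The adelic Heisenberg group of the prime-to-$p$ Tate module acts on $\mc{W}(X)$ \cite[\S4]{Mu2}, and a count of ranks shows that each fiber is its irreducible Schr\"odinger representation.

Restriction to the zero section, $R\pi_*\mc{L}\to\Oc_Z$, gives a morphism
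\[ \theta:\mc{W}(X)\to\Oc_Z[i]. \]
It lies in the equivariant derived category for any group acting on $(Z,X,\lambda)$. It is compatible with base change, and takes products of abelian schemes to cup products. In particular, let $\Gamma$ act on $(X,\lambda)$ over $Z$, let $\mc{F}$ be a vector bundle on $Z$, and let
\[ w\in H^0(Z,R^i\pi_*\mc{L}\otimes\mc{F})^\Gamma=H^i_\Gamma(X',\mc{L}\otimes\mc{F}). \]
Then $\theta(w)\in H^i(B\Gamma\times Z,\mc{F})$ is the restriction of $w$ to the zero section.

\subsection{Comparison with the Weil representation}\label{ss.weil}
Let $n\geq2$ be even, and let $W$ be the hyperbolic Hermitian $\Oc$-module of rank $n$. Let $H$ and $\wt{H}$ be its isometry and similitude groups; $\wt{H}$ is an inner form of $\mathrm{GSp}_{2n}$, split over $\RR$. QM schemes of rank $n$ with prime-to-$p$ level structure form a tower $\Sh$ of smooth PEL Shimura varieties of type C over $\Lambda$, with an action of $\wt{H}(\Ap)$. The boundary of the minimal compactification has codimension $2n-1$. Let $\Sh^+$ be the connected component, at infinite level, on which the level structure is an isometry, and let $A$ be the universal QM scheme.

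Let $R\subset\wt{G}\times\wt{H}$ be defined by $\nu(g)\nu(h)=1$. The Weil representation of $R(\Ap)$ (see \cite{GT}) is realized on the space $\mc{S}$ of $\Lambda$-valued Schwartz functions on $(V\otimes\Ap)^{n/2}$, with $G(\Ap)$ acting linearly. An element $(g,h)\in R(\Ap)$ with $g\in\wt{G}(\Zp)$ also acts geometrically on $\Sh^+$ and on $V\otimes A$, preserving $\lambda$.

\begin{proposition}\label{prop.weil}
There is an isomorphism $\mc{W}(V\otimes A)\cong\mc{S}\otimes\mc{N}^{-1}$ over $\Sh^+$, equivariant for the Heisenberg group and for all these elements $(g,h)$. Here $\mc{N}$ is a power of the Hodge line bundle on $\Sh$, with the action of $\wt{H}(\Ap)$ twisted by a power of $|\nu|$ so that the center acts trivially.
\end{proposition}
\begin{proof}
By the Stone--von Neumann theorem, $\mc{W}=\mc{S}\otimes\mc{N}'$ for the equivariant line bundle $\mc{N}'$ of Heisenberg-equivariant maps $\mc{S}\to\mc{W}$. We must identify $\mc{N}'$.

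Over $\CC$, pull back to the Siegel half space. The tower of models of $V\otimes A$ becomes a constant family of real tori with varying complex structure. The theta distribution identifies the smooth sections of $\mc{L}$ on this tower with $\mc{S}\otimes\mc{S}_\infty$, where $\mc{S}_\infty$ is the smooth Schr\"odinger representation of the real Heisenberg group. The Dolbeault differential acts only on $\mc{S}_\infty$. Its cohomology is therefore a holomorphic line bundle on the half space that is homogeneous under $R(\RR)$. Since the theta distribution is invariant under $R(\QQ)$, the bundle $\mc{N}'_\CC$ is the associated automorphic line bundle.

On this homogeneous bundle the identity component of $G(\RR)$ acts trivially, being perfect. The scalars $(z,z^{-1})$ act trivially too, as $n$ is even. This gives an equivariant isomorphism $\mc{N}'_\CC\cong\mc{N}^{-1}_\CC$ with $\mc{N}$ as stated. It descends to finite level, where it is algebraic because the boundary has codimension at least two. At finite level, $\Sh^+$ is smooth over $\Lambda$ with irreducible special fiber \cite{La1}. So a constant multiple of the isomorphism extends over $\Lambda$.
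\end{proof}

In particular, for any QM scheme $A$ of even rank, the geometric action of $G(\Zp)$ on $\mc{W}(V\otimes A)$ extends to a smooth action of $G(\Ap)$. At a prime where $V$ has a self-dual lattice, we call a section \emph{spherical} if it is fixed by the corresponding lattice in the Heisenberg group. In the model $\mc{S}$, this means that its local factor is the characteristic function $\Phi_0$ of the standard lattice.

\subsection{The lift and its Hecke eigenvalues}\label{ss.lift}
We now take $n=8$ and work over $k$. Let $\Sigma\supset S$ be a finite set of primes not containing $p$. Let $K_G\subset G(\Ap)$ and $K_H\subset H(\Ap)$ be neat compact open subgroups, hyperspecial outside $\Sigma$, with $K_G$ mapping into $K$. Then $\varphi$ pulls back to the closed oriented three-manifold
\[ Y=G(\Zp)\bs(\HH\times G(\Ap)/K_G). \]
Let $\mc{S}_0\subset(\mc{S}\otimes k)^{K_G}$ be a finite-dimensional $K_H$-stable space of vectors that are spherical outside $\Sigma$. By Proposition \ref{prop.weil}, $\theta$ defines a class in $H^8(Y\times\Sh^+/K_H,\mc{S}_0^\vee\otimes\mc{N})$. On the component of $Y$ indexed by $g\in G(\Ap)$, it is the theta class of $g\mc{S}_0$. We set
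\[ \Theta(\varphi)=\int_Y\varphi\cup\theta\ \in\ H^6(\Sh^+/K_H,\mc{S}_0^\vee\otimes\mc{N}). \]

\begin{proposition}\label{prop.hecke}
Suppose that $\Theta(\varphi)\ne0$. Then for some $i\le6$ and some level $K'$ hyperspecial outside $\Sigma$, the space $H^i(\Sh/K',\mc{N})$ contains a Hecke eigenvector whose Satake parameters $t_\ell\in\Spin_{17}(k)$, $\ell\notin\Sigma\cup\{p\}$, satisfy:
\begin{enumerate}
\item the eigenvalues of $\eta(\ell)\std(t_\ell)$ are the roots of $\As_\ell$ divided by $\ell$, together with $\ell^j$ for $-6\le j\le6$;
\item if $\ell=vv^c$ splits, then $\tr\spin(t_\ell)=\ell^{-11}(a_v+a_{v^c})\prod_{j=1}^6(1+\ell^j)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Enlarge $K_G$ and $K_H$ to levels $\wt{K}_G$ and $\wt{K}_H$ in the similitude groups, by multiplying by the same small group of scalars at $\Sigma$ and taking hyperspecial subgroups elsewhere. We extend $\Theta(\varphi)$ to $\Sh/\wt{K}_H$ as one does for any similitude theta lift. For $(g,h)\in R(\Ap)$, use on the component $\Sh^+h$ the lift of the right translate of $\varphi$ by $g$, formed with $(g,h)\mc{S}_0$. This is independent of the representative by the equivariance in Proposition \ref{prop.weil}. On the other components use zero.

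The morphism $\theta$ does not depend on a level, so the construction commutes with pullback and trace on both sides. Consequently, an identity between Hecke operators acting on $\Phi_0$ in the Weil representation at $\ell$ gives the same identity between their actions on $\varphi$ and on $\Theta(\varphi)$.

We use two such identities. Both have coefficients in $\ZZ[1/\ell]$, and so hold over $k$. The first is Rallis's theorem \cite{Ra}: the spherical Hecke algebra of $\mathrm{Sp}_{2n}$ acts on $\Phi_0$ through that of $\mathrm{O}_4$, by the homomorphism dual to
\[ t\mapsto\eta(\ell)\big(t\oplus\mathrm{diag}(\ell^{n-2},\dots,\ell^{2-n})\big). \]
This gives (1). The second is Eichler's commutation relation for $T(\ell)$ (\cite[\S3]{Yo}, \cite[IV.5]{Fr}). For split $\ell$ it says that $T(\ell)$ acts on $\Phi_0$ as a constant times the sum over the $2(\ell+1)$ lattices given by isotropic planes mod $\ell$. That sum is $T_v+T_{v^c}$. When $T(\ell)$ is normalized to have Satake transform $\tr\spin$, the constant is $\ell^{-1/2}\prod_{j=1}^{n-2}(\ell^{j/2}+\ell^{-j/2})$, as one checks by evaluating at $0$. This gives (2).

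Finally, let $K'\subset\wt{K}_H$ be an open normal subgroup, obtained by shrinking at $\Sigma$, that acts trivially on $\mc{S}_0$. The spaces $H^i(\Sh/K',\mc{N})$, $i\le6$, are finite-dimensional by the higher Koecher principle, recalled in \S\ref{ss.coherent}. By the Hochschild--Serre spectral sequence, our eigenvalues occur in one of them. They then extend to an eigensystem of the full spherical Hecke algebra.
\end{proof}

\section{Theta classes on a Shimura curve}\label{sec.curve}
Here we study the theta class of a module $V'$ of signature $(1,1)$. In \S\ref{ss.double} we identify the theta class of $V'\oplus(-V')$ with an Eisenstein class. In \S\ref{ss.separation} we combine this with Lemma \ref{lem.Lvalue} to separate ideal classes.

Let $C/\Lambda$ be a connected component of the moduli space of QM schemes of rank one with level $3$ structure, and let $\mc{A}$ be the universal abelian surface. The curve $C$ is smooth and, since $B$ is a division algebra, proper. Kodaira--Spencer identifies $\Omega=\Omega^1_C$ with the Hodge line bundle. By the volume formula, the genus satisfies
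\begin{equation}\label{eq.genus}
g(C)-1\in\Zp^\times\cdot\prod_{q\mid\Delta}(q-1).
\end{equation}

\subsection{The hyperbolic module}\label{ss.double}
Let $\mathbb{V}$ be the hyperbolic skew-Hermitian module of rank two. Its connected isometry group is
\[ \mathbb{G}=\{(g,b)\in\GL_2\times B^\times:\det g=\Nrd b\}/\mathbb{G}_m. \]
The abelian scheme $\mathbb{V}\otimes\mc{A}$ is $\mc{A}\times\mc{A}^\vee$ with its Poincar\'e bundle $\mc{P}$, and $R^2\pi_*\mc{P}=\Omega^{-1}$. Fourier expansion along $\mc{A}^\vee$ identifies $\mc{W}(\mathbb{V}\otimes\mc{A})\otimes\Omega$ with the flat bundle whose fiber is the Schwartz space of $B\otimes\Ap$. On this space $\mathbb{G}(\Ap)$ acts by the Weil representation, extending the geometric action of the elements of $\mathbb{G}(\Zp)$ of positive determinant. Explicitly, $\SL_2$ acts by the Weil representation of $(B,\Nrd)$, the group $B^1$ by left translation, and the monodromy by right translation.

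The canonical generator of $R^2\pi_*\mc{P}\otimes\Omega$ is the characteristic function $\Phi_0$ of $\widehat{\Oc}_B$. It is fixed by the pairs $(g,b)$ with $g$ of level $\Gamma_0(\Delta)$ and $b\in\widehat{\Oc}_B^\times$.

For a Schwartz function $\Phi$ invariant under the monodromy, take the component of $\theta(\Phi)$ in $H^1(\mathrm{Stab}(\Phi),\Lambda)\otimes H^1(C,\Omega)$ and apply the trace. This gives a homomorphism $\mathfrak{e}_\Phi:\mathrm{Stab}(\Phi)\to\Lambda$.

For a hyperbolic $g\in\SL_2(\ZZ)$, let $\Psi(g)\in\ZZ$ be its Rademacher symbol. This is the integral of $E_2^*(\tau)d\tau$ from $\tau$ to $g\tau$ along the axis of $g$, where $E_2^*$ is the non-holomorphic completion of $E_2=1-24q-\cdots$. For $m\mid\Delta$ and $g\in\Gamma_0(\Delta)$, let $g_m$ be the conjugate of $g$ by $\mathrm{diag}(m,1)$.

\begin{lemma}\label{lem.eisenstein}
There is $c_0\in\Lambda^\times$ such that, for all hyperbolic $g\in\Gamma_0(\Delta)$ and all $b\in\Oc_B^1$,
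\[ \mathfrak{e}_{\Phi_0}(g,b)=c_0\sum_{m\mid\Delta}\mu(m)\Psi(g_m). \]
\end{lemma}
\begin{proof}
We may compute over $\CC$. Put $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. We first show that if $j$ is a positive integer and $u_j$ fixes $\Phi$, then, with a universal sign,
\begin{equation}\label{eq.residue}
\mathfrak{e}_\Phi(u_j)=\pm j\,(g(C)-1)\,\Phi(0).
\end{equation}

Identify $B_\RR$ with $M_2(\RR)$. Over the upper half plane, $y\mapsto a=y\binom{\tau}{1}$ identifies $B_\RR$ with $\mathfrak{a}=\mathrm{Lie}\,\mc{A}=\CC^2$. Thus each $y$ defines a holomorphic section of $\mathfrak{a}$, which we call flat. After Fourier expansion, the archimedean factor of the Dolbeault complex of $\mc{P}\otimes\Omega$ is a Koszul complex. It consists of the $(0,*)$-forms on the total space of $\mathfrak{a}$, rapidly decreasing along the fibers, with values in $\wedge^*\mathfrak{a}\otimes\wedge^2\mathfrak{a}^\vee$. The differential is $\mathsf{D}=\bar\partial+a\wedge$.

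The section $\Phi$ is represented by $\Phi\otimes\psi$, where $\psi$ is the closed Mathai--Quillen form of total degree two. We need only that its $\wedge^2$-component equals $1$ at $a=0$. Restriction to the zero section sends $\Phi\otimes\psi'$ to $\sum_{y\in\Oc}\Phi(y)\,y^*\psi'_0$, where $\psi'_0$ is the $\wedge^0$-component.

Put
\[ \langle v,a\rangle=2\pi i\,\frac{\det(v,\bar a)}{\tau-\bar\tau},\qquad \kappa(v,a)=2\pi i\,\det(v,a)\,\frac{d\bar\tau}{(\tau-\bar\tau)^2}. \]
Then $\langle a,a\rangle=2\pi i\Nrd y$, and $\bar\partial\langle v,a\rangle=\kappa(v,a)$ along a flat section. The element $u_s$ is the shear $(y,y')\mapsto(y,y'+s\lambda^-y)$. Up to sign, its infinitesimal generator is therefore multiplication by $\langle a,a\rangle$ plus contraction with the part of $\bar\partial\langle\cdot,a\rangle$ that vanishes on flat sections. This generator equals $[\mathsf{D},\iota]$, where
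\[ \iota=(\text{contraction with }\langle\cdot,a\rangle)\pm(\text{contraction with }\kappa); \]
the second term cancels the remaining part $\kappa(\cdot,a)$ of $\bar\partial\langle\cdot,a\rangle$.

Hence $u_j\psi-\psi=\mathsf{D}\int_0^ju_s\iota\psi\,ds$, and $\mathfrak{e}_\Phi(u_j)$ is represented by the $(0,1)$-form
\[ \pm\sum_{y\in\Oc}\Phi(y)\Big(\int_0^j\exp(2\pi is\Nrd y)\,ds\Big)\,y^*(\iota\psi)_0. \]
If $y\ne0$ and $\Phi(y)\ne0$, then $j\Nrd y$ is a non-zero integer and the integral vanishes. The term $y=0$ is $\pm j\Phi(0)\kappa$. Kodaira--Spencer sends $\det$ to $\pm d\tau/2\pi i$, so the trace of $\kappa$ is
\[ \pm\frac1{2\pi i}\int_C\frac{d\tau\wedge d\bar\tau}{(\tau-\bar\tau)^2}=\pm\frac{\mathrm{area}(C)}{4\pi}=\pm(g(C)-1). \]
This proves \eqref{eq.residue}.

At a good prime, the Hecke operators of the three commuting copies of $\SL_2$ act in the same way on $\Phi_0$, by Eichler's commutation relation. Those of the monodromy copy act on $H^1(C,\Omega)$ by their degrees. So the Hecke operators of the other two copies act on $\mathfrak{e}_{\Phi_0}$ by their degrees. No cusp form has this property. Therefore $\mathfrak{e}_{\Phi_0}$ vanishes on the cocompact group $\Oc_B^1$, and on $\Gamma_0(\Delta)$ it is determined by its values on unipotent elements.

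For $\alpha\in\SL_2(\ZZ)$, the value $(\alpha\Phi_0)(0)$ is the product of $-1/q$ over the primes $q\mid\Delta$ with $\alpha\notin\Gamma_0(q)$. Multiplied by $\prod_{q\mid\Delta}(1-q)$, these numbers are the constant terms at the cusps of $\sum_{m\mid\Delta}\mu(m)mE_2(m\tau)$. By \eqref{eq.residue}, $\mathfrak{e}_{\Phi_0}$ is the period homomorphism of this series times
\[ c_0=\pm(g(C)-1)\Big/\prod_{q\mid\Delta}(q-1). \]
This is a unit by \eqref{eq.genus}.
\end{proof}

\subsection{Separating ideal classes}\label{ss.separation}
From now on $C$ denotes the special fiber. Suppose that $V=\langle\delta\rangle\oplus V'$ as in \S\ref{ss.V}, and let $E$ be the real quadratic field attached to $T$; it is unramified at $p$. Let $\Sigma\supset S$ be a finite set not containing $p$ or $\ell_0$, outside of which this decomposition also holds for the self-dual lattices. Put
\[ M=H^0(C,\mc{W}(V'\otimes\mc{A})\otimes\Omega). \]
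The theta class for the trivial group is a functional $\theta:M\to H^1(C,\Omega)=k$. We use the same letter for its tensor powers.

Let $Z=C^6$, and let $A_1/Z$ be the product of the six universal surfaces. It is a QM scheme of rank six, so $T(\Ap)\subset G(\Ap)$ acts on
\[ \mc{W}(V\otimes A_1)=\mc{W}(\langle\delta\rangle\otimes A_1)\otimes\mc{W}(V'\otimes A_1). \]
It acts through the second factor, and hence on $M^{\otimes6}$.

Let $\Cl=T(\Zp)^+\bs T(\Ap)$, where $+$ denotes total positivity. For an integer $\ff$ prime to $p$, let $\Oc_\ff\subset E$ be the order of conductor $\ff$, and let $U_\ff\subset T(\Ap)$ be the image of $\widehat{\Oc}_\ff^\times$ under $a\mapsto a/\bar a$. Then $\Cl/U_\ff$ is the narrow class group of $\Oc_\ff$. A character of it is totally odd exactly when it is non-trivial on $-1\in T(\Zp)$.

\begin{proposition}\label{prop.separation}
Let $\ff$ be a sufficiently high power of $\prod_{q\in\Sigma}q$. There is a $U_\ff$-invariant $w\in M^{\otimes6}$, spherical at $\ell_0$, such that for $t\in T(\Ap)$,
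\[ \theta(tw)\neq0\iff t\in T(\Zp)U_\ff. \]
\end{proposition}

Before the proof we make a change of normalization. Identifying $V'\oplus(-V')$ with $\mathbb{V}$ embeds $T\times T$ in $\mathbb{G}$. For suitable embeddings of $E$ in $M_2(\QQ)$ and $B$,
\[ (a/\bar a,1)\mapsto(a,\bar a),\qquad(1,a/\bar a)\mapsto(a,a). \]
The first factor gives an action of $T(\Ap)$ on $M$ itself. By Schur's lemma, its sixth tensor power differs from the action above by a smooth character. This character is unramified outside $\Sigma$, where both actions fix the spherical vectors, so it is trivial on $U_\ff$ for $\ff$ large. Proposition \ref{prop.separation} is thus the same statement for the two actions, and we use the new one.

\begin{lemma}\label{lem.stickelberger}
Let $\ff'$ be prime to $p\ell_0$ and divisible by every prime in $\Sigma$. There are a $U_{\ff'}$-invariant $w\in M$, spherical at $\ell_0$, and a function $f:\Cl/U_{\ff'}\to\ZZ$ such that $\theta(tw)=f(t)$ in $k$, and
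\[ \sum_t\chi(t)f(t)=\pm12\,\zeta\,L(0,\chi) \]
for every totally odd $\chi$ of exact conductor $\ff'$, where $\zeta$ is a value of $\chi$.
\end{lemma}
\begin{proof}
The group $\Gamma_0(\Delta)$ is the stabilizer of a system of lattices $(L_m)_{m\mid\Delta}$ in $\QQ^2=E$. Choose $g_0\in\mathbb{G}(\Ap)$ that moves each $L_m$ to a lattice $L_m'$ of conductor $\ff'/m$, and moves $\Oc_B$ to a maximal order containing $\Oc_{\ff'}$. At primes dividing $\ff'$, the freedom in the second choice lets us match the determinant with the reduced norm. At the other primes we take $g_0$ to carry the standard lattice to the self-dual lattice of $V'\oplus(-V')$.

Let $\varepsilon$ be the totally positive fundamental unit of $\Oc_{\ff'}$. The section
\[ \Phi=g_0\Phi_0\in H^0\big(C,\mc{W}(V'\otimes\mc{A})\otimes\mc{W}((-V')\otimes\mc{A})\otimes\Omega\big) \]
is fixed by $U_{\ff'}\times1$ and by $(1,\varepsilon^2)$. Consider the theta class of $-V'$ for the infinite cyclic group generated by $\varepsilon^2$. Its component in $H^1(\ZZ)\otimes H^0(C,-)$ is a homomorphism from the $\varepsilon^2$-invariants of $\mc{W}((-V')\otimes\mc{A})$ to $\Oc_C$. Applying it to $\Phi$ gives $w\in M$. Since theta classes are multiplicative,
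\[ \theta(tw)=\pm\mathfrak{e}_{(t,1)\Phi}(1,\varepsilon^2). \]

Let $t=a/\bar a$. By strong approximation, $(t,1)\Phi$ is the translate of $\Phi_0$ by a rational element of positive determinant. By Lemma \ref{lem.eisenstein}, after scaling $w$ we may therefore take
\[ f(t)=\sum_{m\mid\Delta}\mu(m)\,\Psi(\text{matrix of }\varepsilon\text{ in an oriented basis of }aL_m'). \]
The term indexed by $m$ factors through $\Cl/U_{\ff'/m}$, so only $m=1$ pairs non-trivially with $\chi$. By the formula of Hecke and Meyer \cite[II.5]{Si}, that term is $\pm12$ times the value at $0$ of the partial zeta function of the narrow class of $aL_1'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.separation}]
We first choose a totally odd character $\chi_0$ of $\Cl$, of order prime to $p$. We want it to be non-trivial on the pro-$q$ group $U_{\ff,q}$ for each $q\in\Sigma$, and otherwise ramified only at one split prime $q_0\neq\ell_0$ with $q_0\not\equiv1\bmod p$. To find it, prescribe it on the groups $U_{\ff,q}$. The only obstruction to extending is its value on a generator $u$ of $T(\Zp)\cap U_\ff$. We correct this by a character of $T(\FF_{q_0})$, which is possible once the order of $u$ mod $q_0$ is divisible by a given integer prime to $p$. That is a Chebotarev condition in a field unramified at $p$, so it is compatible with $q_0\not\equiv1\bmod p$.

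Let $P_0$ be the $p$-part of $\Cl/U_\ff$, and write $t_p$ for the $p$-component of a class $t$. Let $\chi=\chi_0^{\pm1}\psi$, where $\psi$ is an even character of $\Cl/U_\ff$ of order prime to $p$. We claim that there is $w_\chi\in M^{\otimes3}$, on which $U_\ff$ acts by $\chi^{-1}$, such that
\begin{equation}\label{eq.wchi}
\theta(tw_\chi)=\begin{cases}\chi(t)^{-1}&\text{if } t_p=1\text{ in }P_0,\\0&\text{otherwise.}\end{cases}
\end{equation}
Given the claim, $w=\sum_\psi w_{\chi_0\psi}\otimes w_{\chi_0^{-1}}$ has the required properties, by orthogonality of characters.

We have $\chi^2\ne1$, since $\chi$ is non-trivial on $U_{\ff,3}$. Take $Q$, $N$ and $\xi$ from Lemma \ref{lem.Lvalue}, with $Q$ avoiding $\Sigma\cup\{q_0,\ell_0\}$. Apply Lemma \ref{lem.stickelberger} to the conductor $\ff'$ of $\chi\xi$. Let $P$ be the $p$-part of $\Cl/U_{\ff'}$, and put
\[ f_\chi=\sum_t\chi(t)f(t)[t_p]\in k[P]. \]
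Because $v_p(L(0,\chi\xi))<1/2$, the image of $f_\chi$ in $k[\ZZ/p^N]=k[y]/y^{p^N}$ vanishes to order less than $p^N/2$. Hence $f_\chi f_\chi^*\ne0$, where $*$ is induced by inversion. Similarly $f_{\chi^{-1}}\ne0$.

The functions $t\mapsto\theta(tw')$, for $U_{\ff'}$-invariant $w'\in M$ spherical at $\ell_0$, form a translation invariant space. It contains $\chi(t)^{-1}f_\chi(t_p)$ and its translates by $P$. It also contains $\chi(t)f_{\chi^{-1}}(t_p)$, and therefore $\chi$ itself, since a non-zero $k[P]$-module has non-zero invariants. As $f_\chi f_\chi^*\neq0$, some product of $f_\chi$ with one of its translates has non-zero sum over $P$. Multiplying three functions, we obtain a $U_{\ff'}$-invariant $w''\in M^{\otimes3}$ with
\[ \theta(tw'')=\chi(t)^{-1}g(t_p),\qquad\sum_Pg\neq0. \]

The $p$-part of $U_\ff/U_{\ff'}$ is that of $\prod_{q\in Q}T(\FF_q)$. By Lemma \ref{lem.Lvalue}(1) it injects into $P$, and the quotient is $P_0$. So $\sum_{u\in U_\ff/U_{\ff'}}\chi(u)uw''$ gives the function $\chi^{-1}g_0$, where $g_0$ is a function on $P_0$ with non-zero sum. Thus $g_0$ is a unit in the local ring $k[P_0]$, and a linear combination of translates gives \eqref{eq.wchi}.
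\end{proof}

\section{Non-vanishing of the lift}\label{sec.nonvanishing}
We now restrict the lift to a neighborhood of the boundary of $\Sh$ lying over $Z=C^6$. This neighborhood is described in \S\ref{ss.chart}. We compute the Fourier--Jacobi expansion in \S\ref{ss.FJ}, and find a non-zero coefficient in \S\ref{ss.coefficient}.

\subsection{A boundary chart}\label{ss.chart}
Let $J\to Z$ be an abelian scheme in the isogeny class of $A_1$, and let $z$ be the tautological $J$-valued point of $A_1$. For $\delta$ in a suitable lattice $\Pi$ of pure quaternions, $\lambda^-\delta$ defines a symmetric rigidified line bundle $\mc{L}_\delta$ on $J$, additive in $\delta$. Then $\Xi=\mathrm{Spec}_J\bigoplus_{\delta\in\Pi}\mc{L}_\delta$ is a torus torsor over $J$, with tautological trivializations $q^\delta:\mc{L}_\delta\to\Oc_\Xi$.

Let $\Bbbk$ be the completed algebraic closure of $k((\varpi))$, with a choice of roots of $\varpi$. Let $\mc{U}$ be the rigid generic fiber of the completion of $\Xi\otimes_k\Oc_\Bbbk$. For a vector bundle $\mc{F}$ on $Z$, taking the coefficient of $q^\delta$ defines a map
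\[ H^6(\mc{U},\mc{F})\to H^6(J,\mc{L}_\delta\otimes\mc{F})\otimes_k\Bbbk. \]

Fix a rational linear form $b$ on the pure quaternions that is positive on the closure of the positive cone minus $0$, and put $Q(x)=b(h(x,x))$. This quadratic form is positive definite on each $V_y^+$.

The point $z$ classifies an extension of $A_1$ by a four-dimensional torus with an action of $\Oc_B$. The trivializations $\varpi^{b(\delta)}q^\delta$ lift $z$ to this extension, and the lift generates a period lattice. The quotient is a QM scheme $A$ of rank eight over $\mc{U}$. This is the usual degenerating family on a boundary chart (\cite[Chapter III]{FC}, \cite[Chapter 6]{La1}), in the rigid form of \cite{BL}.

We freely replace $J$ by an isogenous cover and enlarge $\Pi$. In particular we arrange that $A$ has a level $3$ structure. We obtain a map from $\mc{U}$ to the analytification of $(\Sh^+/K_H)_\Bbbk$, where $K_H$ is the principal level $3$ subgroup. By relative GAGA, $\mc{W}(V\otimes A)$ and $\theta$ can be computed analytically over $\mc{U}$.

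\subsection{The Fourier--Jacobi expansion}\label{ss.FJ}
A model of $V\otimes A$ has the form $\wt{X}/L$. Here $L\subset V$ is a lattice, and $\wt{X}$ is an extension of a model $X_1$ of $V\otimes A_1$ by a torus whose character group is the dual lattice $L^\sharp\subset V$. The pullback of $\mc{L}$ to $\wt{X}$ comes from the bundle $\mc{L}_1$ on $X_1$. For $x\in L^\sharp$ we have a point $x\otimes z\in X_1(J)$, and $(x\otimes z)^*\mc{L}_1=\mc{L}_{h(x,x)}$.

Let $\mathsf{t}_x$ be translation by $x\otimes z$. The theorem of the square and the trivialization $\varpi^{Q(x)}q^{h(x,x)}$ identify $\mathsf{t}_x^*\mc{L}_1$ with the part of weight $x$ of the direct image of $\mc{L}$ from $\wt{X}$ to $X_1$. In these terms, $y\in L$ acts on $X_1$ by $\mathsf{t}_y$, and carries weight $x$ to weight $x+y$ by $\mathsf{t}_y^*\mathsf{t}_x^*=\mathsf{t}_{x+y}^*$. This is the functional equation for the Fourier coefficients of theta functions \cite[II.5]{FC}.

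\begin{lemma}\label{lem.FJ}
Let $\mc{F}$ be a vector bundle on $Z$. To a $k$-valued Schwartz function $f$ on $V\otimes\Ap$ and a section $w\in H^0(Z,\mc{W}(V\otimes A_1)\otimes\mc{F})$ one can attach a section $s(f,w)$ of $\mc{W}(V\otimes A)\otimes\mc{F}$ over $\mc{U}$, such that:
\begin{enumerate}
\item $g\,s(f,w)=s(gf,gw)$ for $g\in G(\Ap)$;
\item if a torsion-free arithmetic group $\Gamma\subset G(\Zp)$ fixes $f$ and $w$, and $\phi\in H^1(\Gamma,k)$, then for positive $\delta$ the coefficient of $q^\delta$ in $\int_{\Gamma\bs\HH}\phi\cup\theta(s(f,w))$ is
\[ \pm\varpi^{b(\delta)}\sum_{x\in\Gamma\bs V,\ h(x,x)=\delta}f(x)\,\phi(\Gamma_x\bs c_x)\,(x\otimes z)^*w. \]
\end{enumerate}
In (2), $w$ is regarded as a class in $H^6(X_1,\mc{L}_1\otimes\mc{F})$.
\end{lemma}
\begin{proof}
We carry out the construction $\Gamma$-equivariantly, allowing $\Gamma$ to be trivial. Choose the model so that $f$ is a function on $L^\sharp/L$ and $w$ is defined on $X_1$. Call a subset of $L^\sharp$ \emph{admissible} if $Q(x)\geq c_1|x|^2-c_2$ on it, for some $c_1>0$ and $c_2$. Let $\mathfrak{F}$ be the space of functions $L^\sharp\to k$ with admissible support.

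For $x\in L^\sharp$, consider the co-oriented submanifold of codimension two
\[ \mc{Z}_x=\{(y,v):x+v\in V_y^+\}\subset\HH\times V_\RR. \]
The group $\Gamma\ltimes L$ acts freely on $\HH\times V_\RR$ and permutes the $\mc{Z}_x$. Choose equivariantly singular cocycles representing their Thom classes, each vanishing on the simplices disjoint from $\mc{Z}_x$. The set of $x$ for which $\mc{Z}_x$ meets a given compact set is admissible. Weighting the cocycles by $f(x)$ therefore defines
\[ \mathrm{Th}(f)\in H^2(\Gamma\ltimes L,\mathfrak{F}). \]

On the Zariski site of $X_1\times_Z\Xi$, consider the $\Gamma\ltimes L$-equivariant sheaf
\[ \mc{H}=\varinjlim_{I\text{ admissible}}\ \prod_{x\in I}\mathsf{t}_x^*\mc{L}_1\otimes\mc{F}. \]
Sections defined over $k$ have norm at most one. The factor $\varpi^{Q(x)}$ thus makes the Fourier series of a section of $\mc{H}$ converge on $\wt{X}$. We obtain an equivariant map from $\mc{H}$ to the direct image of $\mc{L}\otimes\mc{F}$ under $\wt{X}\to X_1\times_Z\Xi$, which is projection followed by specialization.

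Computing with a finite affine cover, $\mc{H}$ has no cohomology below degree six. Its $H^6$ is the module of functions on $L^\sharp$ with admissible support and values in $H^6(X_1\times_Z\Xi,\mc{L}_1\otimes\mc{F})$. Multiplication by $w$ and the edge map give
\[ H^2(\Gamma\ltimes L,\mathfrak{F})\to H^2(\Gamma\ltimes L,H^6(\mc{H}))\to H^8_{\Gamma\ltimes L}(\mc{H})\to H^8_\Gamma(\wt{X}/L,\mc{L}\otimes\mc{F}). \]
The last group is the space of $\Gamma$-invariant sections of $R^8\pi_*\mc{L}\otimes\mc{F}$. We define $s(f,w)$ to be the image of $\mathrm{Th}(f)$. It is unchanged on shrinking $\Gamma$ or the model.

For (1), pass to the cover of $\mc{U}$ on which the torsion of $A_1$ is trivialized and all prime-to-$p$ roots of the periods are chosen. There the Heisenberg group is generated by three kinds of elements. Torsion points of the torus multiply the part of weight $x$ by a character of $x$, and so multiply $f$ by that character. Roots of periods translate $x$ by the formula preceding the lemma, and so translate $f$. Torsion points of $X_1$ act on $w$. Thus $s$ is a Heisenberg-equivariant map from the tensor product of the Schr\"odinger models on $V\otimes\Ap$ and $(V\otimes\Ap)^3$ to the one on $(V\otimes\Ap)^4$. By Schur's lemma it is the standard identification tensored with a map of line bundles. The group $G(\Ap)$ acts linearly in all three models, which gives (1).

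For (2), restrict to $\Gamma\subset\Gamma\ltimes L$ and to the zero section. By naturality of the edge map, the component of $\theta(s(f,w))$ in $H^2(\Gamma,k)\otimes H^6(\mc{U},\mc{F})$ is the image of $\mathrm{Th}(f)|_\Gamma$ under
\[ \mathfrak{F}\to H^6(\mc{U},\mc{F}),\qquad f'\mapsto\sum_xf'(x)\,\varpi^{Q(x)}q^{h(x,x)}(x\otimes z)^*w. \]
Only finitely many $x$ with $h(x,x)=\delta$ lie in an admissible set. For such $x$, the submanifold $\mc{Z}_x$ meets $\HH\times\{0\}$ transversally along $c_x$. So the coefficient of $q^\delta$ is Poincar\'e dual to the sum of the closed geodesics $\Gamma_x\bs c_x$, with the stated weights.
\end{proof}

\subsection{A coefficient with one term}\label{ss.coefficient}
\begin{theorem}\label{thm.nonvanishing}
The data in \S\ref{ss.lift} can be chosen so that $\ell_0\notin\Sigma$ and $\Theta(\varphi)\ne0$.
\end{theorem}
\begin{proof}
Choose a neat level $K_0\subset G(\Ap)$ mapping into $K$, which is hyperspecial outside $S$ and pro-$q$ at each $q\in S$. By Theorem \ref{thm.geodesic} there is $\gamma\in\SL_1(D)$, with image in $G(\Zp)\cap K_0$, such that $\varphi(\gamma)\ne0$ and $\tr\gamma=\tau$ is as in that theorem.

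If $\varepsilon^{\pm1}$ are the eigenvalues of $\gamma$, then its eigenvalues on $\RR^{3,1}$ are $\varepsilon^{2},\varepsilon^{-2},1,1$. Let $\Sigma$ consist of $S$ and the primes dividing $\tau^2-4$. Outside $\Sigma$, the number $\varepsilon^2-1$ is a unit, so the fixed submodule of $\gamma$ is a unimodular summand of rank one. Choose a generator $x$ of it over $\Oc_B[1/\Sigma]$. Then $\delta=h(x,x)$ is positive, $\gamma\in T(\Zp)$, and we are in the situation of \S\ref{ss.separation}.

Take $\ff$ and $w'\in M^{\otimes6}$ as in Proposition \ref{prop.separation}, with $U_\ff\subset K_0$. The element $\gamma$ is topologically unipotent at each prime of $\Sigma$. Hence $\gamma^j\in U_\ff$ for some $j$ prime to $p$, and $\varphi(\gamma^j)\ne0$.

Let $\mc{G}\subset\mc{W}(\langle\delta\rangle\otimes A_1)$ be the direct image of $\mc{L}$ from a model on which its degree is supported on $\Sigma$. Put
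\[ \mc{F}=\mc{G}^\vee\otimes\Omega^6_Z,\qquad w=\mathrm{id}_{\mc{G}}\otimes w'\in H^0(Z,\mc{W}(V\otimes A_1)\otimes\mc{F}). \]
The map $x\otimes z$ is the inclusion of the first factor of $(\langle\delta\rangle\otimes A_1)\times(V'\otimes A_1)$. Therefore
\begin{equation}\label{eq.restriction}
(x\otimes z)^*(tw)=\theta(tw')\cdot\mathbf{1}\qquad\text{for }t\in T(\Ap),
\end{equation}
where $\mathbf{1}\in H^6(J,\mc{L}_\delta\otimes\mc{F})$ is the product of $\mathrm{id}_{\mc{G}}$ with the generator of $H^6(Z,\Omega^6_Z)$. This class is non-zero, because $\mc{G}$ is a direct summand of the direct image of $\mc{L}_\delta$ and has rank prime to $p$.

Enlarge $\Sigma$, still avoiding $p$ and $\ell_0$, so that $w$ is spherical outside $\Sigma$. Let $K_1$ be the stabilizer of $w$ in $K_0$. Take a $K_0$-stable lattice $\widehat{L}\subset V\otimes\Ap$ that is self-dual outside $\Sigma$ and small at $\Sigma$. Orbit maps are open, so we may assume that every vector of norm $\delta$ in $x+\widehat{L}$ lies in $K_1x$. Let $f$ be the characteristic function of $x+\widehat{L}$, and let $K_G$ be its stabilizer in $K_1$. Then $U_\ff\subset K_G$, and the vectors of norm $\delta$ in the support of $f$ form the single orbit $K_Gx$.

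By Lemma \ref{lem.FJ}(1), $s(f,w)$ is a section of $\mc{S}_0\otimes\mc{N}^{-1}\otimes\mc{F}$ for some $\mc{S}_0$ as in \S\ref{ss.lift}. Pull $\Theta(\varphi)$ back to $\mc{U}$, contract with $s(f,w)$, and take the coefficient of $q^\delta$. Lemma \ref{lem.FJ}, applied on each component of $Y$, expresses the result as a sum over the $G(\Zp)$-orbits of pairs $(gK_G,x')$ with $x'\in V\cap gK_Gx$. By Witt's theorem we may take $x'=x$, and then $g\in T(\Ap)$. Using \eqref{eq.restriction}, the coefficient is
\[ \pm\varpi^{b(\delta)}\sum_{t\in T(\Zp)\bs T(\Ap)/(T(\Ap)\cap K_G)}\varphi(c_{x,t})\,\theta(tw')\cdot\mathbf{1}, \]
where $c_{x,t}\subset Y$ is the closed geodesic given by $c_x\times\{t\}$.

By Proposition \ref{prop.separation}, only $t=1$ contributes, and $\theta(w')\ne0$. Also $\varphi(c_{x,1})\neq0$, because $\varphi(\gamma^j)$ is an integer multiple of it. Hence $\Theta(\varphi)\ne0$.
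\end{proof}

\section{Galois representations}\label{sec.galois}
In \S\ref{ss.coherent} we attach a $\Spin_{17}$-valued Galois representation to the eigenvector of Proposition \ref{prop.hecke}. In \S\ref{ss.proofs} we extract $r$ and $\rho$ from it.

\subsection{Coherent cohomology and a definite inner form}\label{ss.coherent}
\begin{proposition}\label{prop.spin}
Let $(t_\ell)$ be the Satake parameters of an eigenvector in $H^i(\Sh/K',\mc{N})$ over $k$, where $i\le6$ and $K'$ is hyperspecial outside $\Sigma$. There is a continuous homomorphism $\mathsf{R}:\Gal(\overline\QQ/\QQ)\to\Spin_{17}(k)$, unramified outside $\Sigma\cup\{p\}$, such that $\std\circ\mathsf{R}$ is semisimple and the semisimple part of $\mathsf{R}(\Frob_\ell)$ is conjugate to $t_\ell$ for all $\ell\notin\Sigma\cup\{p\}$.
\end{proposition}
\begin{proof}
\emph{Reduction to degree zero.} By Lan's higher Koecher principle \cite[Theorem 2.5]{La2}, the cohomology of $\mc{N}$ agrees with that of its canonical extension to a toroidal compactification in degrees less than the codimension of the minimal boundary minus one. Here that bound is $14$. The eigensystem has trivial central character and so is self-dual. By Serre duality it occurs in the cohomology of a subcanonical extension.

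Boxer \cite{Bo} and Goldring and Koskivirta \cite[Theorem 8.2.1]{GK} prove, using generalized Hasse invariants, that on a PEL variety of type C with good reduction every such eigensystem occurs in degree zero after tensoring with a power of the Hodge line bundle. So ours occurs on a mod $p$ modular form.

\emph{Evaluation at supersingular points.} We follow Serre \cite{Se2} and Ghitza \cite{Gh} (see \cite[\S4]{Ho} for the adelic formulation on modular curves). Choose a superspecial point, and let $I$ be its group of self-quasi-isogenies. This is an inner form of $\wt{H}$, compact modulo center at infinity, with $I(\Ap)=\wt{H}(\Ap)$. The prime-to-$p$ isogeny class of the point is $I(\Zp)\bs I(\Ap)/K'$, and it meets every connected component.

Our form vanishes to finite order along this set. Its leading Taylor coefficient is a non-zero algebraic modular form on $I$, valued in a smooth finite-dimensional representation of $I(\ZZ_p)$, with the same eigenvalues. The center acts trivially on it. Thus the eigensystem occurs in the locally constant $k$-valued functions on
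\[ \mc{Y}=I^{\mathrm{ad}}(\QQ)\bs I^{\mathrm{ad}}(\mathbb{A}_f)/K^p, \]
for a neat $K^p$ hyperspecial outside $\Sigma$.

\emph{A congruence with a Steinberg form.} Let $\mc{V}$ be the localization at our eigensystem of the continuous functions on $\mc{Y}$ with values in the integers of a large $p$-adic field, and let $\overline{\mc{V}}\ne0$ be its reduction. Let $P$ be the image in $I^{\mathrm{ad}}(\QQ_p)$ of a parahoric subgroup of $I^{\mathrm{der}}(\QQ_p)$, and let $P^+\subset P$ be an open normal pro-$p$ subgroup. Since $P$ acts freely on $\mc{Y}$, the module $\overline{\mc{V}}$ is an injective smooth representation of $P$. So $c_1=\mathrm{vol}(P^+)\dim\overline{\mc{V}}^{P^+}$ is positive and independent of $P$ and $P^+$.

For an algebraic representation $\mathsf{V}$ of $I^{\mathrm{ad}}$, injectivity also shows that $\dim\Hom_P(\mathsf{V},\mc{V}[1/p])$ is the inner product over $P/P^+$ of the Brauer characters of $\mathsf{V}$ and $\overline{\mc{V}}^{P^+}$. Let the highest weight of $\mathsf{V}$ tend to infinity along a regular ray. By the Weyl character formula, the trace on $\mathsf{V}$ of each non-trivial element of finite order is $o(\dim\mathsf{V})$. Hence
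\[ \dim\Hom_P(\mathsf{V},\mc{V}[1/p])=\big(c_1\mathrm{vol}(P)^{-1}+o(1)\big)\dim\mathsf{V}. \]
The alternating sum of $\mathrm{vol}(P)^{-1}$ over the facets of a chamber is non-zero \cite[\S3]{Se1}. So for large $\mathsf{V}$ there is an automorphic representation $\pi$ of $I^{\mathrm{ad}}$, of weight $\mathsf{V}$ and lifting our eigensystem, for which $\pi_p|_{I^{\mathrm{der}}(\QQ_p)}$ has non-zero Euler--Poincar\'e characteristic.

By Casselman's theorem \cite[XI.3]{BW}, the unitary representation $\pi_p$ is a character or a twist of the Steinberg representation. Strong approximation excludes the first case. After twisting by a quadratic character of conductor $p$, which we undo at the end, the twist is unramified.

\emph{Conclusion.} A representation of regular weight on an inner form, with an unramified twist of the Steinberg representation at one place, transfers to a cuspidal cohomological representation of the quasi-split form. The transfer has the same property at that place and the same unramified components \cite[Proposition 6.3]{KS}. To such a representation of $\mathrm{GSp}_{16}$, \cite[Theorem A]{KS} attaches a $\mathrm{GSpin}_{17}(\overline\QQ_p)$-valued Galois representation, unramified and matching the Satake parameters at the unramified odd primes other than $p$. It lands in $\Spin_{17}$ because the central character is trivial.

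Reduce it mod $p$, and project to the Levi factor of a minimal parabolic subgroup containing the image. As $p$ is odd, the standard representation of the result is semisimple.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss.proofs}
Let $\chi$ be a Hecke character of $F$ with $\chi^2=1$, unramified at $p$ and $\ell_0$. After enlarging $S$, the twist $\varphi\otimes\chi$ satisfies our hypotheses, with eigenvalues $\chi(v)a_v$. Theorem \ref{thm.nonvanishing} and Propositions \ref{prop.hecke} and \ref{prop.spin} then give a homomorphism $\mathsf{R}_\chi$. Its Frobenius classes satisfy the conclusions of Proposition \ref{prop.hecke} at all but finitely many primes, including $\ell_0$.

\begin{proof}[Proof of Theorem \ref{thm.A}]
Consider the virtual representation
\[ r_\chi=\eta\otimes(\std\circ\mathsf{R}_\chi)-\sum_{j=-6}^6\cyc^j. \]
By Proposition \ref{prop.hecke}(1), the Chebotarev theorem and the Brauer--Nesbitt theorem, $r_\chi$ is independent of $\ell_0$, and $r_\chi=r_1\otimes\chi|_{\mathbb{A}_\QQ^\times}$. The only constituents that can occur negatively in $r_\chi$ are powers of $\cyc$. Taking $\chi|_{\mathbb{A}_\QQ^\times}$ ramified at a prime other than $p$, we see that none occurs negatively in $r_1$.

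So $r=r_1\otimes\cyc$ is a four-dimensional representation. It is unramified at $\ell_0$, with Frobenius polynomial $\As_{\ell_0}$, and $\ell_0$ was arbitrary. Uniqueness follows from the Chebotarev theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Over $k$, orthogonal representations that are isomorphic are isometric. By Theorem \ref{thm.A}, the restriction of $\std\circ\mathsf{R}_\chi$ to $\Gal(\overline F/F)$ is thus an orthogonal sum of $r_\chi$ and $\bigoplus_{|j|\le6}\cyc^j$. Restrict the spin representation to $\mathrm{GSpin}_4\times\mathrm{GSpin}_{13}$, and recall that $\mathrm{GSpin}_4$ consists of the pairs in $\GL_2\times\GL_2$ with equal determinants. We obtain two-dimensional representations $\rho_\chi,\rho_\chi'$ of $\Gal(\overline F/F)$, of determinant $\cyc$ and unramified above $\ell_0$, such that
\begin{align*}
\spin\circ\mathsf{R}_\chi&\cong(\rho_\chi\oplus\rho_\chi')\otimes\cyc^{-11}\otimes\bigotimes_{j=1}^6(1\oplus\cyc^j),\\
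\rho_\chi\otimes\rho'_\chi&\cong r\otimes\chi\chi^c.
\end{align*}
By Proposition \ref{prop.hecke}(2),
\begin{equation}\label{eq.traces}
\tr(\rho_\chi\oplus\rho'_\chi)(\Frob_v)=\chi(v)a_v+\chi(v^c)a_{v^c}
\end{equation}
for all but finitely many good $v$, including those above $\ell_0$. The tensor product determines the pair up to order and a common quadratic twist. So we may assume that $\rho_\chi\cong\epsilon\chi\rho_1$ and $\rho_\chi'\cong\epsilon\chi^c\rho_1'$ for a character $\epsilon$ with $\epsilon^2=1$.

Let $L$ be the field cut out by $\rho_1\oplus\rho_1'$. It contains $\mu_p$, so the degree one places that split in $L$ are good. At almost all of them, \eqref{eq.traces} for the trivial character gives $a_v+a_{v^c}=4$. If moreover $\chi(v)=\chi(v^c)$, then \eqref{eq.traces} for $\chi$ gives $\epsilon(v)=1$. Hence $\epsilon$ or $\epsilon\chi\chi^c$ factors through $\Gal(L/F)$. The same argument, applied to the pairs $(\rho_1,\rho_1')$ for two choices of $\ell_0$, shows that $L$ is independent of $\ell_0$. In particular $L/F$ is unramified outside $Sp$.

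In either case there are representations $\sigma_\chi,\sigma_\chi'$ of $\Gal(L/F)$, of determinant $\cyc$, with
\[ \rho_\chi\oplus\rho_\chi'\cong\chi\sigma_\chi\oplus\chi^c\sigma_\chi'. \]
Suppose that $\chi\chi^c$ is non-trivial on $\Gal(\overline L/L)$. Then every element of $\Gal(L/F)$ is the Frobenius of infinitely many degree one places with $\chi(v)=\chi(v^c)$. Whether such a place is good depends only on that element, so we may speak of good elements. By \eqref{eq.traces}, $\sigma_\chi\oplus\sigma_\chi'$ and $\rho_1\oplus\rho_1'$ have the same trace on good elements. When $\chi(v)\ne\chi(v^c)$ we now know both $a_v+a_{v^c}$ and $a_v-a_{v^c}$, and we find
\begin{equation}\label{eq.final}
a_v=\tr\sigma_\chi(\Frob_v).
\end{equation}
This holds for all but finitely many good $v$ with $\chi(v)\neq\chi(v^c)$, including those above $\ell_0$.

Fix one such $\chi$, and let $\rho$ be the semisimplification of $\sigma_\chi$. Given a good place $v_0$, repeat the construction with $\ell_0$ the prime below $v_0$. Use a character $\chi'$ such that $\chi'(v_0)\ne\chi'(v_0^c)$, and such that $\chi'\chi'^c$ is ramified at a place where $L$ and $\chi\chi^c$ are not. Every element of $\Gal(L/F)$ is the Frobenius of infinitely many degree one places at which both $\chi\chi^c$ and $\chi'\chi'^c$ equal $-1$. By \eqref{eq.final}, $\rho$ and $\sigma_{\chi'}$ have the same trace on good elements. Applying \eqref{eq.final} to $\chi'$ at $v_0$ gives $\tr\rho(\Frob_{v_0})=a_{v_0}$. Since $\det\rho=\cyc$, the characteristic polynomial is $P_{v_0}$.
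\end{proof}

\begin{thebibliography}{99}
\bibitem{Ash} A.~Ash, \emph{Galois representations attached to mod $p$ cohomology of $\GL(n,\ZZ)$}, Duke Math. J. 65 (1992).
\bibitem{BH} T.~Berger and G.~Harcos, \emph{$\ell$-adic representations associated to modular forms over imaginary quadratic fields}, Int. Math. Res. Not. (2007).
\bibitem{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).
\bibitem{Bo} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, Harvard thesis, arXiv:1507.05922.
\bibitem{CV} F.~Calegari and A.~Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).
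\bibitem{Ch} M.~B. Christensen, \emph{Linking numbers and non-holomorphic Siegel modular forms}, arXiv:2410.17231; \emph{Linking numbers and special differential characters in arithmetic hyperbolic manifolds}, arXiv:2610.18503.
\bibitem{CS} T.~Coulhon and L.~Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{DHRV} H.~Darmon, M.~Harris, V.~Rotger and A.~Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).
\bibitem{DK} S.~Dasgupta and M.~Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. 197 (2023).
\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012).
\bibitem{FC} G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
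\bibitem{Fr} E.~Freitag, \emph{Siegelsche Modulfunktionen}, Springer, 1983.
\bibitem{GT} W.~T. Gan and W.~Tantono, \emph{The local Langlands conjecture for $\mathrm{GSp}(4)$, II: the case of inner forms}, Amer. J. Math. 136 (2014).
\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
\bibitem{Gh} A.~Ghitza, \emph{Hecke eigenvalues of Siegel modular forms (mod $p$) and of algebraic modular forms}, J. Number Theory 106 (2004).
\bibitem{GK} W.~Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem{GKMP} S.~Gukov, V.~Krushkal, L.~Meier and D.~Pei, \emph{A new approach to $(3+1)$-dimensional TQFTs via topological modular forms}, preprint, 2025.
\bibitem{HST} M.~Harris, D.~Soudry and R.~Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields, I}, Invent. Math. 112 (1993).
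\bibitem{Ho} S.~Howe, \emph{The spectral $p$-adic Jacquet--Langlands correspondence and a question of Serre}, Compos. Math. 158 (2022).
\bibitem{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{Ka} K.~Kallal, \emph{Algebraic theory of indefinite theta functions}, seminar lectures at the Institute for Advanced Study and the University of Michigan.
\bibitem{KMRT} M.-A. Knus, A.~Merkurjev, M.~Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
\bibitem{KS} A.~Kret and S.~W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).
\bibitem{KN} D.~Kriz and A.~C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem{KM} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
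\bibitem{La1} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.
\bibitem{La2} K.-W. Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. 23 (2016).
\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem{Mu1} D.~Mumford, \emph{Abelian varieties}, Oxford Univ. Press, 1970.
\bibitem{Mu2} D.~Mumford, with M.~Nori and P.~Norman, \emph{Tata lectures on theta III}, Birkh\"auser, 1991.
\bibitem{Ra} S.~Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{Se1} J.-P. Serre, \emph{Cohomologie des groupes discrets}, Ann. of Math. Stud. 70, Princeton Univ. Press, 1971.
\bibitem{Se2} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).
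\bibitem{Si} C.~L. Siegel, \emph{Advanced analytic number theory}, Tata Institute of Fundamental Research, 1980.
\bibitem{Ta} R.~Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields, II}, Invent. Math. 116 (1994).
\bibitem{Yo} H.~Yoshida, \emph{Siegel's modular forms and the arithmetic of quadratic forms}, Invent. Math. 60 (1980).
\end{thebibliography}

\end{document}
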